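# Quantum Teichmüller representations are square-integrable, and their von Neumann dimensions are the quantum volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the mapping class group representations of quantum Teichmüller theory, for every punctured surface, all real boundary lengths and every $\hbar>0$. They embed in multiples of the twisted regular representation. Apart from the three-punctured sphere, they are therefore never irreducible, and they generate II$_1$ factors. Their von Neumann dimensions are polynomial deformations of Mirzakhani's volumes, namely the quantum volumes of the Virasoro minimal string. The proof rests on an operator version of the McShane–Mirzakhani identity.

## 1. Introduction

Let $\Sigma_{g,n}$ be a surface of genus $g$ with punctures $p_1,\dots,p_n$, where $n\ge1$ and $2g-2+n>0$. Let $\Gamma_{g,n}$ be its pure mapping class group. For $\hbar>0$ and $\mathbf L\in\mathbb R^n$, quantum Teichmüller theory [K1, CF, FG] gives a projective unitary representation $\rho_{\mathbf L}$ of $\Gamma_{g,n}$ on $\mathcal H_{\mathbf L}\cong L^2(\mathbb R^{3g-3+n})$.

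### Previous results

- Funar and Kashaev [FK] computed the central extension arising from Kashaev's quantization. Kim [Ki] constructed the $\rho_{\mathbf L}$ explicitly and computed their phase constants.
- Kashaev [K2] diagonalized a Dehn twist. Faddeev and Takhtajan [FT] gave a complete proof of the eigenfunction expansion.
- Teschner [T] established factorization along simple closed curves. Schrader and Shapiro [SS] proved the algebraic modular functor conjecture in type $A$.
- Baverez, Guillarmou, Kupiainen, Rhodes and Xie [B+] constructed the conjecturally equivalent unitary representations on Virasoro conformal blocks.

These results do not say which representation $\rho_{\mathbf L}$ is. To my knowledge, it was not known whether $\rho_{\mathbf L}$ is irreducible, or whether it is tempered.

Physics gives two hints. Verlinde [V] proposed that the inner product of conformal blocks is an integral over Teichmüller space. Collier, Eberhardt, Mühlmann and Rodriguez [C+] used an index formula to assign a formal dimension, the *quantum volume*, to the quantization of moduli space. This number varies continuously with the parameters, so it is not an ordinary dimension.

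### New results

Put

$$w_L(P)=\frac{\sinh(L/2\hbar)}{L\,(\cosh(P/\hbar)+\cosh(L/2\hbar))},\qquad \mathcal G_L(s)=\int_{\mathbb R}\frac{w_L(P)\,dP}{1+e^{P+s}},\qquad d\nu(x)=\frac{x\,dx}{8\pi^2\hbar}\quad(x>0),$$

with $w_0$ defined by continuity. Set $V_{0,3}=1$ and $V_{1,1}(L)=\int\mathcal G_L\,d\nu$. In all other cases, with $\mathbf L'=(L_2,\dots,L_n)$ and unstable terms omitted, define

$$\begin{aligned}V_{g,n}(\mathbf L)={}&\iint\mathcal G_{L_1}\!\big(\tfrac{x+y}2\big)\Big[V_{g-1,n+1}(x,y,\mathbf L')+\!\!\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\{2,\dots,n\}}}\!\!V_{g_1,|I|+1}(x,\mathbf L_I)\,V_{g_2,|J|+1}(y,\mathbf L_J)\Big]d\nu(x)\,d\nu(y)\\&+\sum_{j=2}^n\int\Big[\mathcal G_{L_1}\!\big(\tfrac{x+L_j}2\big)+\mathcal G_{L_1}\!\big(\tfrac{x-L_j}2\big)\Big]V_{g,n-1}(x,\mathbf L'\setminus L_j)\,d\nu(x).\end{aligned}\tag{1}$$

We have $\mathcal G_L(s)=\Pr(X_1+\hbar X_2+LX_3>s)$ for independent variables, with $X_1,X_2$ standard logistic and $X_3$ uniform on $[-\frac12,\frac12]$. The integrals in (1) thus reduce to even moments, and $V_{g,n}$ is a polynomial in the $L_j^2$. For example,

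$$V_{1,1}=\frac1{24}\Big(\frac{\hbar+\hbar^{-1}}4+\frac{L^2}{16\pi^2\hbar}\Big),\qquad V_{0,4}=\frac{\hbar+\hbar^{-1}}4+\sum_j\frac{L_j^2}{16\pi^2\hbar}.$$

As $\hbar\to0$, (1) becomes Mirzakhani's recursion [Mi] for $(8\pi^2\hbar)^{3g-3+n}V_{g,n}$. With $\hbar=b^2$ and $L_j=4\pi bP_j$, it is the recursion [C+, (2.13)] for the quantum volumes. Indeed, Fourier inversion shows that the kernel there is $y\,\mathcal G_{4\pi by}(2\pi bx)$.

Call a projective representation *square-integrable* if it embeds in a multiple of the regular representation twisted by its cocycle.

**Theorem A.** *For all $g,n,\hbar,\mathbf L$ as above, $\rho_{\mathbf L}$ is square-integrable, and its von Neumann dimension is*
$$\dim_{\Gamma_{g,n}}\mathcal H_{\mathbf L}=V_{g,n}(\mathbf L).$$

An oriented essential simple loop $a$ based at $p_1$ has a closed curve on its right and one on its left. Let $\ell'_a,\ell''_a\ge0$ be their quantum length operators, defined in §3. If the right curve surrounds a single puncture $p_j$, put $\ell'_a=-L_j$ instead. If the left curve does, put $\ell''_a=L_j$.

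**Theorem B (quantum McShane identity).** *In the strong operator topology on $\mathcal H_{\mathbf L}$,*
$$\sum_a\mathcal G_{L_1}\Big(\frac{\ell'_a+\ell''_a}2\Big)=1 .$$

**Corollary C.** *Let $(g,n)\ne(0,3)$. For $(g,n)=(1,1)$, replace the group by $PSL_2(\mathbb Z)$ and the dimension by $2V_{1,1}$.*

1. *$\rho_{\mathbf L}$ generates the twisted group von Neumann algebra. This algebra and its commutant are II$_1$ factors, so $\rho_{\mathbf L}$ has no irreducible subrepresentation.*
2. *Up to projective equivalence, $\rho_{\mathbf L}$ is the only square-integrable representation with its cocycle class and its dimension.*
3. *$\rho_{\mathbf L}$ is projectively faithful and has no almost invariant vectors. Every element of infinite order has absolutely continuous spectrum.*
4. *For the once-punctured torus, $\rho_L$ is projectively equivalent to the restriction to $PSL_2(\mathbb Z)$ of the holomorphic discrete series of weight $k=1+\frac{\hbar+\hbar^{-1}}4+\frac{L^2}{16\pi^2\hbar}$.*

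Closed surfaces, higher rank and non-real $\hbar$ are not treated here.

### Method

We deduce Theorem A from Theorem B by Mirzakhani's unfolding. To prove Theorem B, we open $p_1$ into a boundary circle with a marked point and construct an operator-valued measure on the simple rays from that point. Its atoms quantize McShane's gaps [Mc], in the form used for crowned surfaces by Huang and by Goncharov and Sun [GS].

The main difficulty is to show that there is no other mass. The classical proof of Birman and Series [BS] uses estimates on one fixed hyperbolic surface, which are not available for operators. We replace it by a mass-transport argument using the unicorn arcs of [HPW].

## 2. Preliminaries

For a positive self-adjoint operator $X$, write $X[\xi]=\|X^{1/2}\xi\|^2$. Sums of positive operators are form sums. We write $\{u,v\}=c$ if $[u,v]=2\pi i\hbar c$ holds in Weyl's exponentiated form.

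### Von Neumann dimension

A *frame* for a projective unitary representation $\rho$ of a countable group $\Gamma$ is a sequence $(\xi_j)$ such that $\sum_{j,\gamma}|\langle\psi,\rho(\gamma)\xi_j\rangle|^2=\|\psi\|^2$ for all $\psi$. A frame exists exactly when $\rho$ is square-integrable. In that case $\operatorname{Tr}_\Gamma X=\sum_jX[\xi_j]$ is the canonical trace on the commutant. It does not depend on the frame, and $\dim_\Gamma=\operatorname{Tr}_\Gamma1$. For $E\geq0$, the definition gives

$$\operatorname{Tr}_\Gamma\sum_\gamma\rho(\gamma)E\rho(\gamma)^*=\operatorname{Tr}E.\tag2$$

### The quantum dilogarithm

Let $\Phi=\Phi^\hbar$ be Faddeev's function, normalized as in [FG]. It is unimodular on $\mathbb R$ and has no zeros or poles in $|\operatorname{Im}x|<\pi(1+\hbar)$. Its poles lie on the negative imaginary axis, the first being a simple pole at $-i\pi(1+\hbar)$. It satisfies

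$$\Phi(x+i\pi\hbar)=(1+e^x)\Phi(x-i\pi\hbar),\qquad\Phi(x+i\pi)=(1+e^{x/\hbar})\Phi(x-i\pi).$$

In horizontal strips it tends to $1$ on the left. On the right it is asymptotic to a constant times $\Phi_\infty(x)=e^{x^2/4\pi i\hbar}$.

The next lemma is the quadratic-form version of a well-known identity (compare [W]).

**Lemma 1.** *If $\{u,x\}=\pm1$, then $e^u+e^{u+x}=\Phi(x)^{\mp1}e^u\Phi(x)^{\pm1}$.*

*Proof.* For the upper sign, take $u=2\pi i\hbar\,\partial_x$. Then $e^{u/2}f=f(\cdot+i\pi\hbar)$, with domain the Hardy space of the strip $0<\operatorname{Im}x<\pi\hbar$. Also $e^{u+x}=\Phi_\infty^{-1}e^u\Phi_\infty$. In the strip $|\Phi|\asymp1+|\Phi_\infty|$, so the form domains agree. On its upper edge $|\Phi|^2=1+|\Phi_\infty|^2$, so the forms agree. Complex conjugation gives the lower sign. ∎

### Quantum Teichmüller spaces

A *surface* $S$ is compact and oriented, with finitely many punctures and exactly one marked point on each boundary circle. Each puncture carries a real number $L_j$. We assume that $S$ has an ideal triangulation, and we allow self-folded triangles. The group $\Gamma(S)$ consists of the mapping classes fixing the punctures and the boundary pointwise.

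*Monogon* means the once-punctured disc, and *annulus* means the unpunctured annulus. Arcs are simple and essential. A *loop* is an arc with both ends at the same vertex.

In a triangulation $\tau$, let $n_{ef}$ count the corners at which $f$ follows $e$ counterclockwise about the vertex. The interior edges carry self-adjoint operators with

$$\{x_e,x_f\}=n_{ef}-n_{fe},\qquad\sum_{\text{half-edges at }p_j}x_e=L_j .$$

The puncture sums span the radical of this bracket [FST, §14]. Hence there is a unique irreducible such system, on a space $\mathcal H(S)$. The flip of an edge $k$ to $k'$ acts by

$$x'_{k'}=-x_k,\qquad x'_e=\Phi(x_k)^{-1}(x_e+n_{ke}x_k)\,\Phi(x_k).\tag3$$

We use the foundational theorem that the resulting system $x^\tau$ does not depend on the sequence of flips leading to $\tau$ [K1, CF, FG, Ki]. At self-folded triangles, (3) uses geometric shear coordinates. This causes no difficulty, because the square and pentagon relations hold in a polygon and survive any gluing of its sides.

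The representation $\rho$ of $\Gamma(S)$ is defined up to phases by $\rho(\gamma)x_e^\tau\rho(\gamma)^*=x_{\gamma e}^{\gamma\tau}$. We also use the standard fact that triangulations containing a given arc are connected by flips of the other edges.

### The model operator

On $L^2(\mathbb R,dP)$, let $z=2\pi i\hbar\,\partial_P$. Define $\ell_0\ge0$ by

$$H_0=e^{-P}+e^z+e^P=2\cosh(\ell_0/2).$$

**Lemma 2.**

(a) *There is a unitary $\Psi:L^2(0,\infty)\to L^2(\mathbb R)$ carrying multiplication by $\lambda$ to $\ell_0$. For compactly supported $f$,*
$$e^{z/2}\Psi f=\int f(\lambda)\,n(\lambda)\,k_\lambda\,d\lambda .$$
*Here $n>0$ is continuous on $(0,\infty)$, and $(k_\lambda)_{\lambda\ge0}$ is a norm-continuous family of unit vectors with $|k_\lambda|^2=w_\lambda$.*

(b) *The strong limits $W_0^\pm=\lim_{t\to+\infty}e^{-2itP}e^{\pm it\ell_0}$ exist. The function $W_0^\pm\Psi f$ is supported on $\pm P>0$. Its value at $\pm\lambda/2$ is $r_\pm(\lambda)f(\lambda)$, where $|r_\pm|^2=2$.*

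(c) *For $\xi$ in the form domain of $H_0$, we have $e^{-P}[e^{it\ell_0^2}\xi]\to e^{\mp\ell_0/2}[\xi]$ as $t\to\pm\infty$.*

*Proof.* Put
$$\kappa_\lambda(P)=\Phi(P+\tfrac\lambda2-i\pi)\,\Phi(P-\tfrac\lambda2-i\pi)\,e^{iP^2/4\pi\hbar+P/2\hbar}.$$
This function is holomorphic for $\operatorname{Im}P>-\pi\hbar$, and $\kappa_\lambda(P+iy)=O(e^{|P|(y-\pi)/2\pi\hbar})$ as $P\to\pm\infty$. For real $P$, the functional equations give
$$|\kappa_\lambda(P)|^{-2}=2\cosh\tfrac P\hbar+2\cosh\tfrac\lambda{2\hbar},\qquad\kappa_\lambda(P+i\pi\hbar)=(2\cosh\tfrac\lambda2-2\cosh P)\,\kappa_\lambda(P-i\pi\hbar).$$

Kashaev's wave function is $\psi_\lambda(P)=\kappa_\lambda(P-i\pi\hbar+i0)$. We quote from [K2] and [FT, Theorem 1] that $\Psi f=\int fn_0\psi_\lambda\,d\lambda$ is unitary, where $n_0^2$ is a constant multiple of $\sinh\frac\lambda2\sinh\frac\lambda{2\hbar}$.

For $f\in C_c^\infty$, the function $F=\Psi f$ lies in the form domain of $H_0$, and $e^{z/2}F=\int fn_0\kappa_\lambda\,d\lambda$. For $G$ in the form domain,
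$$\int F(P+i\pi\hbar)\overline{G(P+i\pi\hbar)}\,dP=\int F(P+2i\pi\hbar)\overline{G(P)}\,dP .$$
To see this, insert $e^{-\epsilon P^2}$, shift the contour and let $\epsilon\to0$. The last integral converges because $e^{|P|/2}G\in L^2$. The difference equation now shows that $\Psi$ diagonalizes the form sum $H_0$. This proves (a), with $k_\lambda=\kappa_\lambda/\|\kappa_\lambda\|$.

The only singularities of $\psi_\lambda$ are simple poles at $P=\pm\lambda/2$. So for $f$ supported in a fixed compact set,
$$\Psi f=\Pi(f_++f_-)+Rf .$$
Here $R$ is Hilbert–Schmidt and $\Pi$ projects onto positive frequencies. The function $f_\pm$ is supported on $\pm P>0$, with $f_\pm(\pm\lambda/2)=r_\pm(\lambda)f(\lambda)$ for smooth functions $r_\pm$.

Replace $f$ by $e^{it\lambda}f$ or $e^{it\lambda^2}f$. These tend weakly to $0$, so the $R$ term vanishes in the limit. As $t\to\pm\infty$, the frequencies of $f_\pm$ tend to $+\infty$ and those of $f_\mp$ tend to $-\infty$. Hence $\|\Psi f-f_\pm\|\to0$. This proves (b), with $|r_\pm|$ fixed by unitarity.

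It also shows that the spectral distribution of $P$ in the state $e^{it\ell_0^2}\xi$ tends to that of $\pm\ell_0/2$ in the state $\xi$. Fatou's lemma gives lower bounds for the limits of $e^{-P}$ and $e^P$. These bounds add up to $H_0[\xi]$, while $e^{-P}+e^P\le H_0$. This proves (c). ∎

## 3. Corners and length operators

Let $S$ be connected, with a marked point $m$ on a boundary circle $\partial$. List the corners of a triangulation at $m$ in counterclockwise order. Give them variables $\eta_c$ by two rules:

- crossing an edge $e$ increases $\eta$ by $x_e$;
- the first and last variables are opposite, and we call them $-P$ and $P$.

Thus $2P$ is the sum of the $x_e$ over the interior half-edges at $m$. Put $h_c=e^{\eta_c}$. Classically this is the horocyclic length of the corner.

If $c$ has sides $e',e''$ and opposite side $e'''$, then
$$\{\eta_c,x_e\}=\delta_{ee'}+\delta_{ee''}-\delta_{ee'''}.\tag4$$
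Indeed, both sides have the same increments from one corner to the next. Both also sum to zero over the first and last corners, which belong to the triangle on $\partial$.

For a loop $b$ at $m$ in the triangulation, let $2u_b$ be the sum of the two corner variables adjacent to $b$ in a triangle on $b$. The two sides of $b$ give the same sum, and $\{u_b,x_e\}=\delta_{be}$.

**Lemma 3.** *A flip merges or splits some corners at $m$. In each case the operator $h$ of the large corner is the sum of those of the two small corners. The other $h_c$ are unchanged, as are the $u_b$ of the unflipped loops.*

*Proof.* Let $x=x_k$, and consider first the linear part of (3). Replace consecutive variables $\eta,\eta+x$ separated by $k$ by the single variable $\eta$. Replace a variable $\eta$ opposite $k$ by the pair $\eta+x,\eta$.

The new increments are those prescribed by (3). The sum of the two corner variables adjacent to any side of the quadrilateral is unchanged, which also preserves the normalization at $\partial$. So these are the new variables, before conjugation by $\Phi(x)^{-1}$.

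By (4), $\{\eta,x\}$ equals $1$ in the merging case, $-1$ in the splitting case, and $0$ for the other corners. Now apply Lemma 1. ∎

Consequently
$$H=\sum_ch_c=2\cosh(\ell/2),\qquad\ell\ge0,$$
is independent of the triangulation and commutes with $\Gamma(S)$. We call $\ell$ the *length operator* of $\partial$, and write $\mathcal Q$ for the form domain of $H$.

For the monogon, $H=2\cosh(L_j/2)$. For the annulus, both marked points give $H=H_0$, with $P=(x_1+x_2)/2$ and $z=(x_1-x_2)/2$.

Cutting a surface $\Sigma$ along an oriented loop $a$ at a puncture gives a surface $\Sigma_a$ with two new boundary circles. The constraint at the puncture determines $x_a$ from the other coordinates. Hence $\mathcal H(\Sigma)=\mathcal H(\Sigma_a)$, equivariantly for the stabilizer $\Gamma(\Sigma_a)$ of $a$. The operators $\ell'_a,\ell''_a$ are the length operators of the new circles, with the sign convention of §1 for monogons.

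### Removing a triangle

Let $S^\circ$ be obtained from $S$ by collapsing $\partial$ to a puncture $p$. Let $\mathcal T$ be the set of triangles $T$ with sides $\partial,e_1,e_2$ and all vertices at $m$. Their half-edges occur in the order $\partial,e_1,e_1,e_2,e_2,\partial$.

Every loop other than $\partial$ at $m$ is the side $e_1$ of exactly one $T$, and the side $e_2$ of exactly one $T$. The set $\mathcal T$ is nonempty unless $S$ is a monogon or an annulus.

Collapsing $\partial$ turns $T$ into a loop $a(T)$ of $S^\circ$. Orient it to start at the corner between $e_1$ and $e_2$. Removing $T$ from $S$ leaves $S_T=(S^\circ)_{a(T)}$.

Put $u_i=u_{e_i}$. The corner variables of $T$ are $-P$, $u_1+u_2$ and $P$, where $P=u_2-u_1$ and $\{u_1,u_2\}=1$. The $u_i$ commute with the coordinates of $S_T$, and together they span all coordinates of $S$. So $\mathcal H(S)=L^2(\mathbb R)\otimes\mathcal H(S_T)$, and the stabilizer $\Gamma(S_T)$ of $T$ acts on the second factor.

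The remaining corner variables at $m$ are $u_1$ or $u_2$ plus a corner variable of $S_T$. If $H',H''$ belong to the two new circles, then
$$H=e^{-P}+e^{u_1}H'+e^{u_1+u_2}+e^{u_2}H''+e^P.\tag5$$

Length operators of different circles commute. This is clear for the annulus. Otherwise, choose $e_1$ to enclose just the second circle. Then $H'$ is the operator of that circle, and it commutes with every term of (5).

We may therefore treat $A=\ell'_{a(T)}/2$ and $B=\ell''_{a(T)}/2$ as numbers. Set $z=u_1$ and
$$G_T=e^{u_1-A}+e^{u_1+u_2}+e^{u_2-B},$$
$$U_T=\Theta(P)\,\Phi(u_2+A),\qquad\Theta(P)=e^{iAP/2\pi\hbar}\,\Phi(P+A-B)\,\Phi(P+A+B).$$
A reduction like the following appears in [NT].

**Lemma 4.** *We have $U_THU_T^*=H_0\otimes1$ and $U_T^*e^{-P}U_T=e^{-P}+e^{u_1+A}$. For $\xi\in\mathcal Q$,*
$$G_T[\xi]=(1+e^{P+A+B})^{-1}\big[e^{z/2}U_T\xi\big].\tag6$$

*Proof.* By Lemma 1, conjugation by $\Phi(u_2+A)$ fixes $e^{u_2\pm B}$ and acts by
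$$e^{-P}+e^{u_1+A}\mapsto e^{-P},\qquad e^{u_1-A}+e^{u_1+u_2}\mapsto e^{u_1-A},\qquad e^P\mapsto e^P+e^{P+u_2+A}.$$
With $z'=z-A$ and $x_\pm=P+A\pm B$, it therefore sends
$$H\mapsto2\cosh P+e^{z'}+e^{z'+x_-}+e^{z'+x_+}+e^{z'+x_++x_-},\qquad G_T\mapsto e^{z'}+e^{z'+x_-}.$$
Conjugation by $\Phi(x_-)$ turns these into $2\cosh P+e^{z'}+e^{z'+x_+}$ and $e^{z'}$. Conjugation by $\Phi(x_+)$ turns the first into $2\cosh P+e^{z'}$. The exponential factor turns $z'$ into $z$. Formula (6) follows from $|\Phi(x_++i\pi\hbar)|^2=1+e^{x_+}$. ∎

## 4. Closing a boundary circle

We prove the version of factorization that we need by a scattering argument (compare [T]). Write $\mathcal H(S^\circ,L)$ for the space with parameter $L$ at $p$. Let $D$ be the Dehn twist about $\partial$, in the direction fixed in the proof.

**Proposition 5.** *Suppose $S$ is not a monogon, and fix a sign. There is a unitary identification*
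$$\mathcal H(S)=\int_{(0,\infty)}^\oplus\mathcal H(S^\circ,\pm\lambda)\,d\lambda$$
*under which $\ell=\lambda$ and $\Gamma(S)$ acts fibrewise through $\Gamma(S^\circ)$, up to phases. The length operators of the other circles, and $\ell'_{a(T)},\ell''_{a(T)}$, act fibrewise as the corresponding operators of $S^\circ$. Finally, $\rho(D)=e^{i\ell^2/8\pi\hbar}$ up to a constant phase.*

*Proof.* Let the triangle of $\tau$ on $\partial$ have sides $\partial,e_1,e_2$, with $e_1$ first at $m$. Its third vertex is now arbitrary. Collapsing it to an edge $e$ gives a triangulation $\tau^\circ$ of $S^\circ$.

Put $y_e=x_{e_1}+x_{e_2}$, and $y_f=x_f$ for the other edges. These operators have the brackets of $\tau^\circ$, and their sum at $p$ is $2P$. The remaining coordinate $x=x_{e_1}$ has $\{x,P\}=1$. Diagonalizing $2P$ thus identifies $\mathcal H(S)$ with $\int_{\mathbb R}^\oplus\mathcal H(S^\circ,L)\,dL$, in a way that depends on $\tau$.

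Consider the strong limit
$$W_\tau=\lim_{t\to+\infty}e^{-2itP}e^{\pm it\ell}.$$
For the annulus it is $W_0^\pm$. Suppose that $\tau$ contains some $T\in\mathcal T$. Since $e^{-2itP}\Phi(u_2+A)e^{2itP}=\Phi(u_2+A-4\pi\hbar t)\to1$, Lemmas 2 and 4 give
$$W_\tau=\Theta(P)^*\,W_0^\pm\,U_T.\tag7$$
In both cases $W_\tau$ is unitary onto the subspace $\pm P>0$ and carries $\pm\ell$ to $2P$.

We now follow $W_\tau$ through flips. A flip at an edge other than $e_1,e_2$ preserves $P$ and $W_\tau$. It acts on $y$ as the corresponding flip of $\tau^\circ$.

Next flip $e_1$, and let $f$ be the half-edge following it at $m$. The new triangle on $\partial$ has sides $\partial,f,k'$. So $\tau^\circ$ is unchanged, while the half-edge at which $\partial$ is inserted advances by one. The linear part of (3) adds $x$ to the sides $f$ and $e_2$ and assigns $-x$ to $k'$. It therefore fixes every $y$ and replaces $x$ by $x+y_f$.

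It follows that $y'=\Phi(x)^{-1}y\Phi(x)$ and
$$e^{-2itP'}=\Phi(x)^{-1}\Phi(x-4\pi\hbar t)\,e^{-2itP}.$$
Thus $W_{\tau'}$ exists if and only if $W_\tau$ does, and $W_{\tau'}=\Phi(x)^{-1}W_\tau$. In particular $W_{\tau'}^*y'W_{\tau'}=W_\tau^*yW_\tau$. A flip at $e_2$ is the inverse of a flip of this kind.

Use one $W_\tau$ to define the identification. By induction on flips, $W_\tau^*y^\tau W_\tau$ acts fibrewise as $x^{\tau^\circ}$ for every $\tau$. The operators $\rho(\gamma)$ commute with $\ell$ and permute these systems. Irreducibility of the fibre systems gives the statement about $\Gamma(S)$.

The operator (7) commutes with $A$ and $B$, which gives the statement about $\ell'_{a(T)}$ and $\ell''_{a(T)}$. For another marked point $m'$, the annulus case is clear. Otherwise write (5) at $m'$, using a loop that encloses only $\partial$. Then $W_\tau$ acts only on the annulus factor and replaces $H'$ by $2\cosh(\lambda/2)$. The result is (5) for $S^\circ$.

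Finally, flip the first edge repeatedly until the insertion point has gone once around $p$. This produces $D\tau$. The composite linear map fixes $y$ and sends $x$ to $x+2P$, so it is conjugation by $e^{iP^2/2\pi\hbar}$. If $C$ is the product of the factors $\Phi^{-1}$, then up to a phase
$$\rho(D)=Ce^{iP^2/2\pi\hbar},\qquad CW_\tau=W_{D\tau}=\rho(D)W_\tau\rho(D)^{-1}.$$
Hence $W_\tau\rho(D)=e^{iP^2/2\pi\hbar}W_\tau$, as required. ∎

We prove Theorems A and B together by induction on $2g-2+n$. For $\Sigma_{0,3}$ the space is $\mathbb C$, the group is trivial, and Theorem B reads $\mathcal G_{L_1}(s)+\mathcal G_{L_1}(-s)=1$. **From now on, assume Theorem A for all surfaces smaller than $\Sigma=\Sigma_{g,n}$.**

**Lemma 6.** *Let $a$ be a loop at $p_1$, and let $S'$ be a component of $\Sigma_a$. Then $\mathcal H(S')$ is square-integrable for $\Gamma(S')$. For the annulus, $\operatorname{Tr}_{\Gamma(S')}f(\ell)=\int f\,d\nu$. If collapsing the $d\in\{1,2\}$ boundary circles of $S'$ gives a stable surface with polynomial $V$, then for bounded Borel $f\ge0$,*
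$$\operatorname{Tr}_{\Gamma(S')}f(\boldsymbol\ell)=\int_{(0,\infty)^d}f(\boldsymbol\lambda)\,V(\boldsymbol\lambda,\dots)\,d\nu^{\otimes d}(\boldsymbol\lambda).$$

*Proof.* The monogon is trivial. In the stable case, apply Proposition 5 to each circle, and write the direct integral with respect to $\nu^{\otimes d}$. The group $\Gamma(S')$ is a central extension of the group of the collapsed surface by the boundary twists $\mathbb Z^d$.

By the induction hypothesis and measurable selection, the fibres have measurable frames $\xi_j(\boldsymbol\lambda)$. Partition $(0,\infty)^d$ into boxes $I$ whose sides have $\nu$-measure $1$. The powers of $e^{i\lambda^2/8\pi\hbar}$ form an orthonormal basis on each side. Summing first over the boundary twists, by Parseval's identity, shows that the vectors $1_I\xi_j$ form a frame. This frame gives the formula.

The annulus is the same argument with one twist and one-dimensional fibres. ∎

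## 5. A measure on simple rays

Give $S$ an auxiliary complete hyperbolic metric of finite area, with geodesic boundary, cusps at the punctures and spikes at the marked points. The geodesic rays from $m$ form an interval, ordered counterclockwise. Let $\mathcal A$ be the countable subset of oriented arcs starting at $m$.

A loop $b$ has two orientations $b^+<b^-$. Its *inner side* is the side lying between them. The extreme elements of $\mathcal A$ are $\partial^+$ and $\partial^-$. We use McShane's elementary observation.

**(G)** If the inner side of $b$ is not a monogon, then $b$ cobounds an annulus with a closed geodesic $\alpha$. Two rays $r^+<r^-$ spiral onto $\alpha$ inside this annulus. No arc lies in $(b^+,r^+]$ or $[r^-,b^-)$, because a ray in the interior of either interval crosses itself before leaving the annulus. If an arc between $b^+$ and $b^-$ is disjoint from $b$, its twists about $\alpha$ converge to $r^+$ in one direction and to $r^-$ in the other.

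For $b\in\mathcal A$, let $F(b)$ be the sum of the forms $h_c$ over the corners preceding $b$, in a triangulation containing $b$. By Lemma 3 it is a well-defined form on $\mathcal Q$.

**Lemma 7.** *If $b<b'$, then $F(b)\le F(b')$.*

*Proof.* This is clear for disjoint arcs, and we induct on the number of crossings. In the universal cover, start $\tilde b$ and $\tilde b'$ at the same lift of $m$. Follow $\tilde b'$ to the first lift of $b$ that it crosses. Then follow that lift to its endpoint on the side of $\tilde b$.

This defines an arc $b''$ that is disjoint from $b$ and crosses $b'$ fewer times than $b$ does. Lifts of $b$ do not cross, so $b\le b''<b'$. Hence $F(b)\le F(b'')\le F(b')$. ∎

A *cut* is a partition of $\mathcal A$ into a nonempty initial segment and a nonempty final segment. For $\xi\in\mathcal Q$, push Lebesgue measure on $(0,H[\xi])$ forward by $t\mapsto\{b:F(b)[\xi]<t\}$. This gives a measure $\mu_\xi$ on cuts.

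Regarding a corner as an interval of cuts, we have $\mu_\xi(c)=h_c[\xi]$. The construction is $\Gamma(S)$-equivariant. Moreover $\mu_{\xi+\psi}\le2\mu_\xi+2\mu_\psi$, since this holds on intervals.

The cuts adjacent to $\partial^\pm$ are the *end cuts*. For $T\in\mathcal T$, no arc lies between $e_1^-$ and $e_2^+$. So exactly three cuts are adjacent to one of these two arcs, and we call them the *gap* of $T$.

Distinct gaps are disjoint. An arc ending at a puncture is an immediate neighbour of both orientations of the loop enclosing it, so its two adjacent cuts lie in gaps. A cut adjacent to no arc is called *irrational*. If $\partial$ is the only boundary circle, every cut is therefore an end cut, a member of a gap, or irrational.

**Lemma 8.** *If $S$ is not a monogon, each end cut has mass $e^{-\ell/2}[\xi]$. The three cuts in the gap of $T$ have masses $e^{u_1-A}[\xi]$, $e^{u_1+u_2}[\xi]$ and $e^{u_2-B}[\xi]$.*

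*Proof.* By Lemma 4,
$$F(e_1^+)\le U_T^*e^{-P}U_T\le F(e_1^-).$$
For the annulus, use $F(e_1)=e^{-P}$ instead. Conjugate by $\rho(D)^j$ and let $j\to\pm\infty$. By Proposition 5 and Lemma 2(c), the middle form tends to $e^{\pm\ell/2}$. By (G), these limits are the supremum and infimum of $F$ over $\mathcal A\setminus\{\partial^\pm\}$. This proves the first claim.

The middle cut of the gap is a corner of $T$. For an arc $b$ of $S_T$ starting on the inner side of $e_1$, we have $F(b)-F(e_1^+)=e^{u_1}\otimes F^{S_T}(b)$. By (G) and dominated convergence, the first cut of the gap has mass $e^{u_1}$ times an end mass of $S_T$. That end mass is $e^{-A}$. For a monogon it is the last corner $e^{L_j/2}$, which equals $e^{-A}$ by our convention. The third cut is symmetric. ∎

## 6. A quantum Birman–Series theorem

From now on $S$ has one boundary circle, $S^\circ=\Sigma_{g,n}$ with $p=p_1$, and $\Gamma=\Gamma(S)$.

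**Proposition 9.** *The irrational cuts have $\mu_\xi$-measure zero for every $\xi\in\mathcal Q$.*

A *flag* $\beta$ is an oriented loop $b\ne\partial^\pm$ at $m$ together with a choice of side. There are finitely many $\Gamma$-orbits of flags. The stabilizer $\Gamma_b$ is $\Gamma(S_T)$, where $T$ has $e_1=b$. By Lemma 6, $\mathcal H(S)$ is square-integrable for $\Gamma_b$.

A triangle $\Delta$ on the chosen side of $b$ has a corner $c(\Delta)$ at the start of $b$ and a corner $c'(\Delta)$ at its end. As $\Delta$ varies, the intervals $c(\Delta)$ are nested, and so are the intervals $c'(\Delta)$. For a cut $\mathfrak a$, put
$$\Omega(\beta,\mathfrak a)=\bigcup\{c(\Delta):\mathfrak a\in c'(\Delta)\}.$$
We show that these sets cover the irrational cuts infinitely often, and then that their masses are summable.

### The covering

**Lemma 10.** *For each irrational cut $\mathfrak r$ there is an arc $a\ne\partial^\pm$ with the following property. For either cut $\mathfrak a$ adjacent to $a$, we have $\mathfrak r\in\Omega(\beta,\mathfrak a)$ for infinitely many flags $\beta$.*

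*Proof.* **Choice of $a$.** Let $r$ be the supremum of the initial segment of $\mathfrak r$. It is a complete simple ray. It is not an arc, since $\mathfrak r$ is irrational.

Nor does $r$ spiral onto a closed geodesic. Otherwise, following $r$, going round the geodesic and returning would give a loop $b$ with $r\in\{r^+,r^-\}$. Then (G) would make $\mathfrak r$ adjacent to $b^+$ or $b^-$. In particular, no nontrivial deck transformation fixes the endpoint $r_\infty$ of a lift $\tilde r$.

By the structure of geodesic laminations [CEG, Ch. I.4], the closure of $r$ is $r\cup\Lambda$ with $\Lambda$ compact and minimal. On each side, $\tilde r$ forms a spike at $r_\infty$ with another boundary leaf of the complement. That leaf cannot be a lift of $r$ or $\partial$, so it lies over $\Lambda$.

Arcs approach $r$ from below. So we can choose $a\in\mathcal A$ whose first intersection with $r\cup\Lambda$ lies on this leaf. The crossings of $r$ with $a$ accumulate at that intersection point.

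**Unicorn loops.** Let $q_1$ be the first point at which $r$ crosses $a$. Let $q_{j+1}$ be the first point after $q_j$ at which $r$ crosses the segment $a(m,q_j)$. This sequence is infinite, and each $b_j=r[m,q_j]\cup a[m,q_j]$ is an embedded loop.

Lift the $q_j$ to points $\tilde q_j$ of $\tilde r$, which starts at $\tilde m$. Let $\tilde a_j$ be the lift of $a$ through $\tilde q_j$, and let $v_j$ be its starting point. Then $b_j$ lifts to a path $\tilde b_j$ from $\tilde m$ to $v_j$.

The lifts of $a$ are locally finite, so $v_j\to r_\infty$. Thus the $b_j$ give infinitely many arcs, and for large $j$ their geodesic representatives cross $a$.

Let $d_j$ be the deck transformation with $d_j\tilde a_j=\tilde a_{j+1}$. If $d_j$ were eventually constant, it would fix $r_\infty$. Hence $d_j\ne d_{j-1}$ for infinitely many $j$. Fix such a large $j$.

**The third vertex.** Consider the sector bounded by the continuations of $\tilde r$ and $\tilde a_j$ beyond $\tilde q_j$. Follow $\tilde r$ from $\tilde q_j$ to $\tilde q_{j+1}$. Then turn into the sector and follow $d_j\tilde b_j$ to its endpoint $v$. We claim that this path never leaves the closed sector.

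Suppose first that $v_j$ and $v_{j+1}$ lie on opposite sides of $\tilde r$. Then the path runs along $\tilde a_{j+1}$ to $v=v_{j+1}$. It cannot cross $\tilde a_j$ or meet $\tilde r$ again.

Suppose next that they lie on the same side. Then the path runs along $\tilde a_{j+1}$ to $d_j\tilde q_j$, and back along $d_j\tilde r$ to $v=d_j\tilde m$. It can leave the sector only where its last part crosses $\tilde a_j$, at a point $q'$. If it does, we obtain a quadrilateral with vertices $\tilde q_j,\tilde q_{j+1},d_j\tilde q_j,q'$.

No lift of $b_j$ crosses the open side $(\tilde q_j,q')$. Such a lift could not cross that side twice. Nor could it cross the other three sides, because $b_j$ is embedded and disjoint from $r(q_j,q_{j+1})$.

So $q'$ projects to the first point after $q_j$ at which $a$ meets $r[m,q_j]$. That point is $q_{j-1}$. Hence $q'=d_j\tilde q_{j-1}$ and $\tilde a_j=d_j\tilde a_{j-1}$. This gives $d_j=d_{j-1}$, a contradiction, and the claim follows.

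**The triangle.** In the first case, the path returns to $b_j$ on the side from which it left and runs away from $q_j$. In the second case it returns on the other side. In both cases it can be pushed off $b_j$ to form an embedded tripod with $b_j$.

Therefore $(\tilde m,v_j,v)$ projects to a triangle $\Delta$ of some triangulation. Since $v$ lies in the sector, $c(\Delta)$ contains $r$ and $c'(\Delta)$ contains $a$. Neither is a side of $\Delta$, because $r$ is not an arc and $a$ crosses $b_j$. ∎

### Two estimates

Fix a flag and put $u=u_b$. For $t\in\mathbb R$, define
$$\varphi_t=\pi^{-1/4}e^{-(u-t)^2/2},\qquad Y_t=H^{-1}\varphi_t,\qquad N_t=Y_t^*HY_t=\varphi_tH^{-1}\varphi_t .$$
These operators commute with $\Gamma_b$. They satisfy $N_t\le1$ and $\int Y_tY_t^*\,dt=H^{-2}$.

**Lemma 11.**

(a) *For every $\sigma>0$, we have $\operatorname{Tr}_{\Gamma_b}N_t^{1/2}\le C_\sigma e^{\sigma|t|}$.*

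(b) *There are $C,\delta>0$ such that, for all $\Delta$ and $t$,*
$$\big\|h_{c(\Delta)}^{1/2}Y_t\,\big(h_{c'(\Delta)}^{1/2}Y_t\big)^*\big\|\le Ce^{-\delta|t|}.$$

*Proof.* (a) Take $T$ with $e_1=b$, so that $u=u_1$, and put $K=H+e^{-u}$. By (5), $K$ is a family of operators $K(A,B)$ on $L^2(\mathbb R)$. It dominates $e^v$ for each
$$v\in\{P,\,-P,\,-u_1,\,u_1+|A|,\,u_2+|B|\}.$$
For a unit vector $f$, Jensen's inequality gives $|A|+|B|\le5\log K[f]$. It also gives $K[f]\ge c_N\big((u_1^2+P^2)[f]\big)^N$ for every $N$.

Take the geometric mean of these bounds and compare with the harmonic oscillator by min–max. The $j$-th eigenvalue of $K(A,B)$ is then at least $c'_Nj^Ne^{(|A|+|B|)/10}$, for every $N$. The measures in Lemma 6 have polynomial densities. Hence $\operatorname{Tr}_{\Gamma_b}K^{-\sigma}<\infty$ for all $\sigma>0$.

Moving $h_c^{1/2}$ past $\varphi_t$ shifts the argument of the Gaussian by an imaginary constant. Also $\|e^{-u/2}\varphi_t\|\le Ce^{-t/2}$. Thus $\|K^{1/2}\varphi_tH^{-1/2}\|^2\le Ce^{|t|}$, that is, $N_t\le Ce^{|t|}K^{-1}$. For $\sigma\le\frac12$, operator monotonicity gives
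$$N_t^{1/2}\le N_t^\sigma\le C^\sigma e^{\sigma|t|}K^{-\sigma}.$$
This proves (a).

(b) Write the two corner operators as $h=e^\eta$ and $h'=e^{\eta'}$, so that $\eta+\eta'=2u$. Since $h,h',e^u\le H$, the norm is at most $\|H^{-1/2}\varphi_t\|^2\le Ce^{-t}$. This handles $t\ge0$.

For $t<0$, complete $\Delta$ to a triangulation. For imaginary $\zeta$,
$$h^\zeta Hh^{-\zeta}=\sum_ce^{2\pi i\hbar\zeta\{\eta,\eta_c\}}h_c=H^{1/2}(1+C_\zeta)H^{1/2}.$$
The bounded operator $C_\zeta$ extends to an entire function of $\zeta$. Triangulations have finitely many combinatorial types. So there is $\delta\in(0,\frac12)$, independent of $\Delta$, with $\|C_\zeta\|\le\frac12$ for $|\zeta|\le\delta$. Put
$$X(\zeta)=h^{1/2-\zeta}H^{-1/2}(1+C_\zeta)^{-1}H^{-1/2}.$$
This is uniformly bounded and strongly continuous on the half-disc $|\zeta|\le\delta$, $\operatorname{Re}\zeta\ge0$, and holomorphic in its interior. For imaginary $\zeta$ we have $h^{1/2}H^{-1}=X(\zeta)h^\zeta$. Define $X'$ in the same way from $h'$.

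For imaginary $\zeta$, the operator in (b) therefore equals
$$X(\zeta)\,\big(h^\zeta\varphi_t^2h'^{\,\zeta}\big)\,X'(\bar\zeta)^*.$$
By the Weyl relations, the middle factor is $\pi^{-1/2}\exp\big(-(u-t+ic_1\zeta)^2+2\zeta u+ic_2\zeta^2\big)$, with real constants $c_1,c_2$ from a finite set. This expression is entire in $\zeta$.

The product is constant on the diameter of the half-disc, hence constant throughout. At $\zeta=\delta$ its norm is at most $Ce^{2\delta t}$. ∎

### Proof of Proposition 9

**Test vectors.** Fix an arc $a\neq\partial^\pm$ and an adjacent cut $\mathfrak a$. Their common stabilizer $\Gamma_a$ is the stabilizer of a loop, so it has a frame $(\xi_j)$. By Lemma 8, $\mu_\psi(\mathfrak a)=M[\psi]$ for an injective positive operator $M$ commuting with $\Gamma_a$.

The vectors $\xi=\min(1,M)^{1/2}\rho(\gamma_0)\xi_j$, with $\gamma_0\in\Gamma_a$, span a dense subspace. Each satisfies
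$$\sum_{\gamma\in\Gamma:\ \gamma\mathfrak a\in c}|\langle\psi,\rho(\gamma)\xi\rangle|^2\le\mu_\psi(c)\tag8$$
for all corners $c$ and all $\psi\in\mathcal Q$. Indeed, a coset $\gamma\Gamma_a$ contributes at most $\mu_\psi(\gamma\mathfrak a)$, and distinct cosets give distinct cuts. Fix such a $\xi$.

**Mass transport.** Fix a flag $\beta$ and $t\in\mathbb R$. Write $Y=Y_t$ and $\epsilon=C^2e^{-2\delta|t|}$, with the constants of Lemma 11(b).

Let $\mathcal I$ be the set of $\gamma\in\Gamma$ such that $\gamma\mathfrak a$ lies in some $c'(\Delta)$. Write $\gamma'\preceq\gamma$ if $\gamma'\mathfrak a$ lies between the end of $b$ and $\gamma\mathfrak a$, inclusively. This total preorder is invariant under $\Gamma_b$.

Let $E_\gamma$ be the positive rank-one operator with $E_\gamma[\psi]=|\langle Y\psi,\rho(\gamma)\xi\rangle|^2$, and put $M_\gamma=\sum_{\gamma'\preceq\gamma}E_{\gamma'}$.

Suppose $\gamma\mathfrak a\in c'(\Delta)$. Put $J=Y^*h_{c(\Delta)}Y$ and $J'=Y^*h_{c'(\Delta)}Y$. By (8), $M_\gamma\le J'\le N_t$. Lemma 11(b) and $J\le1$ give $J^{1/2}(J'+\epsilon)J^{1/2}\le2\epsilon$. Hence
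$$J\le2\epsilon(J'+\epsilon)^{-1}\le2\epsilon(M_\gamma+\epsilon)^{-1}.$$
It follows that
$$h_{c(\Delta)}[YY^*\rho(\gamma)\xi]=\operatorname{Tr}JE_\gamma\le2\epsilon\operatorname{Tr}\widehat E_\gamma,\qquad\widehat E_\gamma=\int_\epsilon^\infty(M_\gamma+s)^{-1}E_\gamma(M_\gamma+s)^{-1}\,ds.\tag9$$

For invertible operators $0<X_1\le X_2$, we have $X_2^{-1}(X_2-X_1)X_2^{-1}\le X_1^{-1}-X_2^{-1}$. Apply this to the operators $M_\gamma+s$ along any finite chain of equivalence classes in $\mathcal I$. The sum telescopes, and we obtain
$$\sum_{\gamma\in\mathcal I}\widehat E_\gamma\le\int_\epsilon^\infty\big(s^{-1}-(N_t+s)^{-1}\big)\,ds=\log(1+N_t/\epsilon)\le(N_t/\epsilon)^{1/2}.$$

The family $\widehat E_\gamma$ is $\Gamma_b$-equivariant. Take $\operatorname{Tr}_{\Gamma_b}$, and use (2), (9) and Lemma 11(a) with $\sigma=\delta/2$. For any choice of coset representatives $\gamma$ and triangles with $\gamma\mathfrak a\in c'(\Delta_\gamma)$, this gives
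$$\sum_{\gamma\in\Gamma_b\backslash\mathcal I}h_{c(\Delta_\gamma)}[Y_tY_t^*\rho(\gamma)\xi]\le2\sqrt\epsilon\,\operatorname{Tr}_{\Gamma_b}N_t^{1/2}\le C'e^{-\delta|t|/2}.$$

**Conclusion.** Integrate over $t$ using Minkowski's inequality, and then take the supremum over the choices of $\Delta_\gamma$. We find
$$\sum_{\gamma\in\Gamma_b\backslash\Gamma}\mu_{H^{-2}\rho(\gamma)\xi}\big(\Omega(\beta,\gamma\mathfrak a)\big)<\infty .$$
By equivariance, and since there are finitely many orbits of flags,
$$\sum_{\text{all flags }\beta}\mu_{H^{-2}\xi}\big(\Omega(\beta,\mathfrak a)\big)<\infty .$$

By Borel–Cantelli, the set of cuts lying in infinitely many $\Omega(\beta,\mathfrak a)$ is $\mu_{H^{-2}\xi}$-null. The vectors $\psi$ for which a given set is $\mu_\psi$-null form a closed subspace of $\mathcal Q$ in the form norm. The vectors $H^{-2}\xi$ span a dense subspace of $\mathcal Q$. So this set is null for every $\psi$.

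By Lemma 10, countably many such sets cover the irrational cuts. ∎

## 7. Proofs of the main results

### Proof of Theorem B

**A fundamental domain.** Fix $T_0\in\mathcal T$ and write $U=U_{T_0}$. Let $I$ be the set of cuts preceding the gap of $T_0$. By Lemmas 8 and 4, its mass is
$$e^{-P}+e^{u_1+A}=U^*e^{-P}U.$$

In the annulus, $D$ is a single flip, which merges the first two corners. So conjugation by $e^{i\ell_0^2/8\pi\hbar}$ sends $e^{-P}$ to $e^{-P}+e^z$. By Proposition 5, the mass of $DI\setminus I$ in $S$ is therefore $U^*e^zU$.

The interval $DI\setminus I$ contains exactly one gap from each $D$-orbit, and no end cut. Let $\mathcal T_0$ be the corresponding set of triangles. The map $T\mapsto a(T)$ is a bijection from $\mathcal T_0$ to the oriented loops at $p_1$. Proposition 9 and Lemma 8 give
$$\|e^{z/2}U\xi\|^2=\sum_{T\in\mathcal T_0}G_T[\xi]\qquad(\xi\in\mathcal Q).$$
Hence there are positive contractions $Z_T$ on the closure $\mathcal K$ of $e^{z/2}U\mathcal Q$ such that
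$$G_T[\xi]=Z_T[e^{z/2}U\xi],\qquad\sum_{T\in\mathcal T_0}Z_T=1.\tag{10}$$

**Almost every length.** Fix a sign, and put $R_T=(\Psi^{-1}\otimes1)U_T$. Each $R_T$ diagonalizes $\ell$. So $R_TR_{T_0}^{-1}$ is a measurable field of unitaries $O_T(\lambda)$.

For $\chi\in\mathcal H(S_{T_0})$ and $\lambda>0$, define $\xi_\varepsilon$ by $R_{T_0}\xi_\varepsilon=\varepsilon^{-1}1_{[\lambda,\lambda+\varepsilon]}\otimes\chi$. By Lemma 2(a), as $\varepsilon\to0$,
$$e^{z/2}U\xi_\varepsilon\to n(\lambda)\,k_\lambda\otimes\chi .$$
In particular $k_\lambda\otimes\chi\in\mathcal K$, and by continuity this holds also for $\lambda=0$. In the tensor decomposition belonging to $T$, Lebesgue differentiation gives, for almost every $\lambda$,
$$e^{z/2}U_T\xi_\varepsilon\to n(\lambda)\,k_\lambda\otimes O_T(\lambda)\chi .$$

Compare (6) with (10), and use $|k_\lambda|^2=w_\lambda$. With $s_T=(\ell'_{a(T)}+\ell''_{a(T)})/2$, we get
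$$Z_T[k_\lambda\otimes\chi]=\mathcal G_\lambda(s_T)[O_T(\lambda)\chi].$$

Realize every $\mathcal H(S^\circ,L)$ on the fixed space $\mathcal H(S_{T_0})$, and let $s_T(L)$ be the operator $s_T$ in this realization. By (7), $R_{T_0}$ differs from the identification of Proposition 5 by a scalar and by the unitary $\Theta(\pm\lambda/2)$ belonging to $T_0$. Hence, for almost every $\lambda$,
$$Z_T[k_\lambda\otimes\chi]=\mathcal G_\lambda\big(s_T(\pm\lambda)\big)\big[\Theta(\pm\lambda/2)^*\chi\big].\tag{11}$$

**Every length.** Both sides of (11) are continuous on $[0,\infty)$. Only the dependence of $s_T(L)$ on $L$ needs comment.

In a triangulation containing $a(T_0)$, the parameter $L$ enters only by adding $L/2$ to one coordinate. A sequence of flips acts by a fixed linear map, followed by conjugation by a product of dilogarithms that is strongly continuous in $L$. The linear map shifts the coordinates of $S_T$ by multiples of $L$ and preserves its puncture sums. Such a shift is implemented by a one-parameter unitary group. So $s_T(L)$ is conjugate to a fixed operator by a strongly continuous unitary family.

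Thus (11) holds for all $\lambda\ge0$. Summing over $T\in\mathcal T_0$ and using (10) proves Theorem B for $L_1=\pm\lambda$. The terms are positive, so weak convergence implies strong convergence. ∎

### Proof of Theorem A

Choose one oriented loop $a$ at $p_1$ from each $\Gamma_{g,n}$-orbit. By Lemma 6, its stabilizer $\Gamma(\Sigma_a)$ has a frame $(\xi_{a,j})$. Let $\mathsf G_a$ be the corresponding term of Theorem B, which commutes with this stabilizer.

By Theorem B, the vectors $\mathsf G_a^{1/2}\xi_{a,j}$ form a frame for $\Gamma_{g,n}$. So $\rho_{\mathbf L}$ is square-integrable, and
$$\dim_{\Gamma_{g,n}}\mathcal H_{\mathbf L}=\sum_{\text{orbits}}\operatorname{Tr}_{\Gamma(\Sigma_a)}\mathsf G_a .$$

If $g\geq1$, the nonseparating oriented loops form one orbit. The separating ones are classified by the ordered splitting of the genus and of the punctures $p_2,\dots,p_n$. By Lemma 6, the splittings with a monogon give the second line of (1), and the remaining orbits give the first line. For $\Sigma_{1,1}$, the cut surface is the annulus, and we get $\int\mathcal G_L\,d\nu$. This completes the induction. ∎

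### Proof of Corollary C

An element with finite conjugacy class commutes with a power of every Dehn twist, so it fixes every simple closed curve. A pure mapping class with this property is trivial, except for the elliptic involution of $\Sigma_{1,1}$ [FM, §3.4]. That involution fixes every arc and so acts as a scalar. Dividing by it doubles the dimension.

The twisted group algebra is therefore a II$_1$ factor. Its nonzero modules are faithful and are classified by their dimension. Those of finite dimension have II$_1$ commutant [GHJ, Ch. 3]. This proves parts 1 and 2, and projective faithfulness.

The representation $\rho_{\mathbf L}\otimes\bar\rho_{\mathbf L}$ embeds in a multiple of the regular representation of a nonamenable group. This excludes almost invariant vectors. The restriction of $\rho_{\mathbf L}$ to an infinite cyclic subgroup embeds in a multiple of $\ell^2(\mathbb Z)$. This proves part 3.

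The holomorphic discrete series of real weight $k>1$ has dimension $(k-1)/12$ over $PSL_2(\mathbb Z)$ [GHJ, J]. Since $H^2(PSL_2(\mathbb Z),U(1))=0$, part 4 follows from part 2 on solving $(k-1)/12=2V_{1,1}(L)$. ∎
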